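\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{csconj}{Cosmetic Surgery Conjecture}
\newtheorem*{clconj}{Cosmetic Closure Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Khr}{\widetilde{\operatorname{Kh}}}
\newcommand{\HF}{\widehat{\operatorname{HF}}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title{Cosmetic surgeries and thin closures of Conway tangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

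\begin{abstract}
We show that the rational closures of a non-split Conway tangle are pairwise distinct as soon as one of them has thin Khovanov homology. This extends the equivariant cosmetic surgery theorem of Kotelskiy, Lidman, Moore, Watson, and Zibrowius from $S^3$ to lens spaces and, more generally, to the two-fold branched cover of any thin link. Two of our results need no symmetry: a three-manifold with torus boundary has no purely cosmetic fillings unless its rational longitude is null-homologous, and the Oriented Knot Complement Conjecture holds in every L-space. We also extend Wang's theorem on band sums from twists to arbitrary rational tangle replacements.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the following pair of conjectures. The symbol $\cong$ stands for orientation-preserving diffeomorphism of three-manifolds and for isotopy of unoriented links.

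\begin{csconj}
Let $M$ be a compact, connected, oriented three-manifold whose boundary is an incompressible torus. If two Dehn fillings satisfy $M(r)\cong M(r')$, then $r=r'$.
\end{csconj}

\begin{clconj}
Let $T$ be a Conway tangle that is not split. If two rational closures satisfy $T(r)\cong T(r')$, then $r=r'$.
\end{clconj}

A Conway tangle is a four-ended tangle $T\subset B^3$, possibly with closed components. It is \emph{split} if some essential curve in $\partial B^3\smallsetminus\partial T$ bounds a disk in $B^3\smallsetminus T$. Split tangles have to be excluded, since twisting along the disk identifies infinitely many closures. The first conjecture goes back to Gordon \cite[Conjecture~6.1]{Gordon}; see also \cite[Problem~1.81]{Kirby}. The second is our name for its counterpart for tangles, which contains the Cosmetic Crossing Conjecture \cite[Problem~1.58]{Kirby}. We do not settle either conjecture in full, but we prove both for large new classes.

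\subsection{Equivariant cosmetic surgeries}

Call a link $L\subset S^3$ \emph{thin} if its reduced Khovanov homology $\Khr(L)$ over the field $\F$ of two elements is supported on a single diagonal. Quasi-alternating links, and in particular non-split alternating links, are thin \cite{MO}. Let $\Sigma(L)$ be the two-fold branched cover, with covering involution $h$. A knot $K\subset\Sigma(L)$ is \emph{strongly invertible} if $h$ preserves $K$ and reverses its orientation. In that case $h$ induces an involution $h_r$ of each surgery $\Sigma(L)_r(K)$.

\begin{theorem}\label{thm:equivariant}
Let $L$ be a thin link and let $K\subset\Sigma(L)$ be a strongly invertible knot whose exterior has incompressible boundary. If an orientation-preserving diffeomorphism $\Sigma(L)_r(K)\to\Sigma(L)_{r'}(K)$ conjugates $h_r$ to $h_{r'}$, then $r=r'$.
\end{theorem}

Taking $L$ to be a two-bridge link, we obtain the equivariant Cosmetic Surgery Conjecture in every lens space with its standard involution.

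The quotient by $h$ of the exterior of $K$ is a ball, in which the branch set is a non-split Conway tangle $T$ having $L$ as a closure. By the Montesinos trick, an equivariant diffeomorphism as in the theorem descends to an equivalence $T(r)\cong T(r')$. So Theorem~\ref{thm:equivariant} follows from our main result.

\begin{theorem}\label{thm:thin}
Let $T$ be a non-split Conway tangle with a thin rational closure. If $T(r)\cong T(r')$, then $r=r'$.
\end{theorem}

The links $T(r)$ and $T(r')$ are not assumed to be thin, and no relation between $r$, $r'$ and the slope of the thin closure is required.

When the thin link is the unknot, Theorems~\ref{thm:equivariant} and~\ref{thm:thin} are the main results of Kotelskiy, Lidman, Moore, Watson, and Zibrowius \cite[Theorems~1.1 and~1.2]{KLMWZ}. Their proof applies Khovanov multicurves to the slopes $\pm2$ and $\pm1/n$, which are the ones left open by the work of Ozsv\'ath and Szab\'o \cite{OSrational}, Wu \cite{Wu}, Ni and Wu \cite{NiWu}, and Hanselman \cite{Hanselman}. Daemi, Lidman, and Miller Eismeier \cite{DLM} have since excluded $\pm1/n$ for all non-trivial knots in $S^3$, and a proof of the whole conjecture for knots in $S^3$ is announced in \cite{OpenAI}. We use none of these results. In place of a list of candidate slopes, we use a monotonicity property of the extreme diagonals of $\Khr(T(r))$.

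Split links are not thin, but they can be treated too.

\begin{theorem}\label{thm:split}
Let $T$ be a non-split Conway tangle without closed components, one of whose rational closures is a split link. If $T(r)\cong T(r')$, then $r=r'$.
\end{theorem}

For slopes at distance one from the split closure, this is Wang's theorem \cite[Theorem~1.1]{Wang}, on which our proof builds. Theorems~\ref{thm:thin} and~\ref{thm:split} together prove the Cosmetic Closure Conjecture for every tangle without closed components that has an alternating closure.

\subsection{Knot complements}

On the way to Theorem~\ref{thm:thin}, we prove two cases of the Cosmetic Surgery Conjecture itself. The \emph{rational longitude} of a three-manifold $M$ with torus boundary is the unique slope of finite order in $H_1(M;\Z)$.

\begin{theorem}\label{thm:longitude}
Let $M$ be a compact, connected, oriented three-manifold with torus boundary whose rational longitude is non-zero in $H_1(M;\Z)$. If $M(r)\cong M(r')$, then $r=r'$.
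\end{theorem}

This reduces the Cosmetic Surgery Conjecture to exteriors of null-homologous knots.

\begin{theorem}\label{thm:Lspace}
The Cosmetic Surgery Conjecture holds for every $M$ that has at least two L-space filling slopes.
\end{theorem}

In particular, the Oriented Knot Complement Conjecture \cite[Problem~1.81~D]{Kirby} holds in all L-spaces:

\begin{corollary}\label{cor:complement}
Let $K$ be a knot in an L-space $Y$ whose exterior has incompressible boundary. Then no non-trivial surgery on $K$ gives back the oriented manifold $Y$. Hence $K$ is determined by its oriented complement.
\end{corollary}

For $Y=S^3$ this is the theorem of Gordon and Luecke \cite{GordonLuecke}, and for null-homologous knots it is due to Gainullin \cite{Gainullin}. Related results under hypotheses on $H_1(Y)$ appear in \cite{LidmanMoore,Ito}. The closest earlier work is a recent paper of Lee \cite{Lee}, which proves Corollary~\ref{cor:complement} when $\pi_1(Y)$ is finite, and the Cosmetic Crossing Conjecture for knots whose two-fold branched cover is an L-space. Lee also proves Theorem~\ref{thm:longitude} when $b_1(M)=1$ and the slopes have distance one from the rational longitude, by showing that the sum of all correction terms is strictly monotone along such slopes. We borrow that idea. For general slopes, monotonicity holds only after a Dedekind sum is subtracted, and the new point is that cosmetic slopes always have the same Dedekind sum. Boyer and Lines \cite{BoyerLines} proved the latter for knots in integer homology spheres.

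\subsection*{Outline}
Section~\ref{sec:review} fixes notation and collects the results that we quote. Section~\ref{sec:dedekind} compares the Dedekind sums of cosmetic slopes. Theorems~\ref{thm:longitude} and~\ref{thm:Lspace} are proved in Section~\ref{sec:floer}, Theorem~\ref{thm:thin} in Section~\ref{sec:thin}, and Theorem~\ref{thm:split} in Section~\ref{sec:split}.

\section{Review of Dehn fillings and their invariants}\label{sec:review}

Khovanov homology and Heegaard Floer homology are taken over $\F$. Singular homology is taken over $\Z$ unless stated otherwise. Throughout, $M$ is a compact, connected, oriented three-manifold with torus boundary.

\subsection{Slopes}\label{subsec:slopes}

The kernel of $H_1(\partial M)\to H_1(M)$ is generated by $gl$, where the primitive class $l$ is the rational longitude and $g\geq1$ is its order. Complete $l$ to a basis $(m,l)$, oriented like the meridian and longitude of a knot in $S^3$. Every slope other than $l$ has the form $pm+ql$ with $p>0$ and $\gcd(p,q)=1$. We record it by
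\[
x=q/p\in\Q,
\]
the \emph{reciprocal} of the usual surgery coefficient, and write $M_x$ for the filling. Fractions are always reduced, with positive denominator. We call $x=q/p<x'=q'/p'$ \emph{neighbours} if $x'-x=1/(pp')$. Any two rational numbers are joined by a monotone chain of neighbours, taken for instance from a Farey sequence.

Let $\Theta$ be the torsion subgroup of $H_1(M)$. Let $A\subset H_1(M)$ be the rank-one subgroup of classes that have a non-zero multiple in the image of $H_1(\partial M)$. Choose $F\in H_2(M,\partial M)$ with $\partial F=\pm gl$ and put $\varphi(a)=a\cdot F$, the sign being chosen so that $\varphi(m)=g$. Every homomorphism $H_1(M)\to\Z$ is given by intersection with a relative class whose boundary is a multiple of $gl$, so its value on $m$ is divisible by $g$. Hence $m\equiv ge$ modulo $\Theta$ for some class $e$, and
\[
A=\Z e\oplus\Theta,\qquad \varphi(e)=1.
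\]
The torsion subgroup of $H_1(M_x)$ is $A/\langle pm+ql\rangle$, of order $gp|\Theta|$. Moreover $b_1(M_x)=b_1(M)-1$, whereas $b_1(M(l))=b_1(M)$. So two distinct slopes with diffeomorphic fillings both differ from $l$ and have the same denominator. We call $x=q/p<x'=q'/p$ a \emph{cosmetic pair} if $M_x\cong M_{x'}$.

\subsection{Dedekind sums}

For $x=q/p$, let
\[
s(x)=s(q,p)=\sum_{k=1}^{p-1}\frac kp\left(\frac{kq}p-\Big\lfloor\frac{kq}p\Big\rfloor-\frac12\right).
\]
This function is odd, has period one, and vanishes on $\Z$. Expanding the sum shows that $12p\,s(x)$ is an integer with
\begin{equation}\label{eq:mod12}
12p\,s(x)\equiv 2q(p-1)(2p-1)-3p(p-1)\pmod{12}.
\end{equation}
If $x=q/p<x'=q'/p'$ are neighbours, then $s(x)=-s(p',p)$ and $s(x')=s(p,p')$. So Dedekind reciprocity takes the form
\begin{equation}\label{eq:reciprocity}
s(x)-s(x')=\frac14-\frac{p^2+p'^2+1}{12pp'}.
\end{equation}

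\subsection{Heegaard Floer homology}

A rational homology sphere $Y$ satisfies $\dim\HF(Y)\geq|H_1(Y)|$, and it is an \emph{L-space} if equality holds. For any closed oriented $Y$ with a torsion spin$^c$ structure $\mathfrak t$, Behrens and Golla define a twisted correction term $\underline d(Y,\mathfrak t)\in\Q$. It is the usual correction term when $b_1(Y)=0$. We need the following case of \cite[Theorem~4.1]{BG}.

\begin{theorem}\label{thm:BG}
Let $W$ be a negative semidefinite cobordism from $Y_0$ to $Y_1$ such that $b_1(Y_0)=b_1(Y_1)$ and $H_1(Y_0;\Q)\to H_1(W;\Q)$ is injective. If a spin$^c$ structure $\s$ on $W$ is torsion on both ends, then
\[
\underline d(Y_1,\s|_{Y_1})-\underline d(Y_0,\s|_{Y_0})\geq\tfrac14\big(c_1(\s)^2+b_2^-(W)\big).
\]
\end{theorem}

When $b_1(M)=1$, let $\Delta_M(t)$ be the Alexander polynomial of the infinite cyclic cover, scaled so that $\Delta_M(1)=1$. The next result is due to Rasmussen and Rasmussen \cite[Propositions~1.3 and~1.4, Corollary~2.3]{RR}. Their proofs apply with coefficients in $\F$, which is the setting of \cite{HRRW}.

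\begin{theorem}\label{thm:RR}
Suppose $M$ has at least two L-space filling slopes. Then $\Delta_M(t)/(1-t)$, expanded in increasing powers of $t$, has non-negative coefficients. If $\partial M$ is incompressible, then the breadth of $\Delta_M$ is one more than the Thurston norm of a generator of $H_2(M,\partial M)$, and so is positive.
\end{theorem}

We also need a standard consequence of the immersed curve description of bordered Floer homology.

\begin{lemma}\label{lem:convex}
If $b_1(M)=1$, then $q/p\mapsto\frac1p\dim\HF(M_{q/p})$ is a convex function on $\Q$.
\end{lemma}

\begin{proof}
Hanselman, Rasmussen, and Watson \cite{HRW} associate with $M$ a collection of immersed curves with local systems in the once-punctured torus $\partial M$. The class of each component in $H_1(\partial M)$ is a multiple of $l$. Their pairing theorem computes $\HF(M(r))$ as the Floer homology of these curves with a straight circle of slope $r$ that misses the puncture. For $r\neq l$ no component is parallel to this circle. The dimension is then the minimal intersection number, weighted by the ranks of the local systems.

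Pull the curves tight as in \cite[Section~7.1]{HRW}. They become concatenations of straight segments from the puncture to itself, in minimal position with every such circle. If $v_1,\dots,v_n\in H_1(\partial M)$ are the classes of the segments, listed with multiplicity, then
\[
\tfrac1p\dim\HF(M_{q/p})=\sum_{i=1}^n\big|(m+\tfrac qp\,l)\cdot v_i\big|.
\]
Each summand is convex in $q/p$.
\end{proof}

\subsection{Tangles}\label{subsec:tangles}

Let $M$ be the two-fold cover of $B^3$ branched over a Conway tangle $T$. Slopes for $T$ correspond to slopes for $M$, and $\Sigma(T(r))=M(r)$. We write $T_x$ for the closure with $\Sigma(T_x)=M_x$.

The tangle $T$ is split if and only if $\partial M$ is compressible. In one direction, a splitting disk lifts to a compressing disk. In the other, represent the compressing slope by a curve disjoint from its image under the covering involution. By the equivariant Dehn lemma \cite{Edmonds}, this curve bounds a disk that is disjoint from its own image, and such a disk projects to a splitting disk.

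A thin link $L$ satisfies $\det L=\dim\Khr(L)>0$. The spectral sequence of Ozsv\'ath and Szab\'o \cite{OSbranched} then shows that $\Sigma(L)$ is an L-space.

\section{Cosmetic slopes have equal Dedekind sums}\label{sec:dedekind}

In this section we make no assumption on the homology of $M$.

\begin{theorem}\label{thm:dedekind}
Every cosmetic pair $x<x'$ satisfies $s(x)=s(x')$.
\end{theorem}

As in \cite{BoyerLines}, we compare signature defects of finite abelian covers. Two difficulties arise when $H_1(M)\neq\Z$. First, canonical covers of the two fillings need not agree over $M$; Lemma~\ref{lem:cover} finds ones that do. Second, the signatures involved cannot be computed exactly. We estimate them instead, and finish with an integrality argument.

Write $r=pm+ql$ and $r'=pm+q'l$ for the two slopes, and $Y$ and $Y'$ for the two fillings.

\begin{lemma}\label{lem:cover}
There is an integer $n\geq1$ such that the maps
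\[
H_1(M)\to H_1(Y)\otimes\Z/n\qquad\text{and}\qquad H_1(M)\to H_1(Y')\otimes\Z/n
\]
have the same kernel, and the preimage of this kernel in $H_1(\partial M)$ is $\langle pm,l\rangle$.
\end{lemma}

\begin{proof}
The image of $H_1(\partial M)$ in $H=H_1(Y)$ is $H_1(\partial M)/\langle r,gl\rangle$, a cyclic group of order $pg$. Let $c$ be a generator. For a prime $\ell$, consider the order of $c$ in $H/\ell^iH$. It equals $1$ for $i=0$, and it equals the $\ell$-part of $pg$ for large $i$. It is multiplied by $1$ or $\ell$ when $i$ increases by one, because $ac\in\ell^iH$ implies $\ell ac\in\ell^{i+1}H$. So for some $i$ it equals the $\ell$-part of $p$. Multiplying these powers $\ell^i$ over the primes dividing $p$, we obtain $n$ such that $c$ has order exactly $p$ in $H/nH$.

The kernel of $H_1(\partial M)\to H/nH$ is then the unique subgroup of index $p$ containing $r$, namely $\langle pm,l\rangle$. It also contains $r'$. Hence $H_1(M)\to H/nH$ factors through a surjection $H_1(Y')\otimes\Z/n\to H/nH$. Since $Y\cong Y'$, these two finite groups have the same order, so the surjection is an isomorphism.
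\end{proof}

Next we recall the construction behind Wall's non-additivity theorem \cite{Wall}. Let $N_1,N_2,N_3$ be compact oriented three-manifolds with a common boundary $S$. Form a four-manifold $X(N_1,N_2,N_3)$ by attaching $N_i\times I_i$ to $S\times D^2$ along $S\times I_i$, where $I_1,I_2,I_3$ are disjoint arcs in $\partial D^2$. Its boundary is the disjoint union of the three manifolds $N_i\cup-N_{i+1}$.

Take coefficients in any field, and let $\Lambda_i$ be the kernel of $H_1(S)\to H_1(N_i)$, a Lagrangian subspace. By the Mayer--Vietoris sequence, the second homology of $X(N_1,N_2,N_3)$ maps onto
\[
\{(a_1,a_2,a_3)\in\Lambda_1\oplus\Lambda_2\oplus\Lambda_3\mid a_1+a_2+a_3=0\},
\]
and the kernel consists of classes carried by the boundary. A triple is represented by a cycle whose part in $S\times D^2$ lies over a tripod in $D^2$. Two tripods can be drawn with a single crossing, and so the intersection number of the triples $(a_i)$ and $(b_i)$ is $a_2\cdot b_3$, up to a universal sign. This has three consequences:
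\begin{enumerate}
\item[(W1)] Modulo its radical, the intersection form depends only on the subspaces $\Lambda_i\subset H_1(S)$.
\item[(W2)] Its rank is at most $\frac12\dim H_1(S)$.
\item[(W3)] It vanishes if $\Lambda_2=\Lambda_3$.
\end{enumerate}

For a slope $v$, let $U_v$ be the solid torus with boundary $\partial M$ in which $v$ bounds a disk. Put
\[
X=X(M,U_r,U_{r'})\qquad\text{and}\qquad X_0=X(U_l,U_r,U_{r'}).
\]
Then
\[
\partial X=Y\sqcup Z\sqcup-Y'\qquad\text{and}\qquad\partial X_0=P\sqcup Z\sqcup-P',
\]
where $Z=U_r\cup-U_{r'}$, and the lens spaces $P$ and $P'$ are the $p/q$- and $p/q'$-surgeries on the unknot. By (W1), the signatures $\sigma(X)$ and $\sigma(X_0)$ are equal.

\begin{lemma}\label{lem:estimate}
We have $|p\,s(x)-p\,s(x')|\leq\frac12$.
\end{lemma}

\begin{proof}
For a $k$-fold cover $\widetilde N\to N$ of closed oriented three-manifolds, put $\df(N)=k\,\eta(N)-\eta(\widetilde N)$, where $\widetilde N$ carries the pulled-back metric. By \cite[Theorem~2.4]{APS}, this number is independent of the metric. If the cover bounds a cover $\widetilde W\to W$, it equals $\sigma(\widetilde W)-k\,\sigma(W)$. For the universal covers of $P$ and $P'$ it equals $4p\,s(x)$ and $4p\,s(x')$, up to a common sign \cite[Proposition~2.12]{APS}.

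Let $\widetilde M\to M$ be the finite cover given by Lemma~\ref{lem:cover}. Its boundary consists of some number $b$ of tori, each of which is the $p$-fold cover of $\partial M$ associated with $\langle pm,l\rangle$. The cover extends over $U_r$ and $U_{r'}$. Applying Wall's construction to the three covers gives a $bp$-fold cover $\widetilde X\to X$. Over $Y$ and $Y'$, this is the cover associated with $H_1\otimes\Z/n$. Every diffeomorphism $Y\to Y'$ therefore lifts, and $\df(Y)=\df(Y')$.

The subgroup $\langle pm,l\rangle$ also defines a $p$-fold cover $\widetilde X_0\to X_0$, which restricts to the universal covers of $P$ and $P'$. Let $\df(Z)$ refer to its restriction to $Z$. The restriction of $\widetilde X$ to $Z$ consists of $b$ copies of this cover. Thus
\begin{align*}
b\df(Z)&=\sigma(\widetilde X)-bp\,\sigma(X),\\
\df(P)-\df(P')+\df(Z)&=\sigma(\widetilde X_0)-p\,\sigma(X_0).
\end{align*}
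Since $\sigma(X)=\sigma(X_0)$, it follows that
\[
\df(P)-\df(P')=\sigma(\widetilde X_0)-\sigma(\widetilde X)/b.
\]
By (W2), $|\sigma(\widetilde X_0)|\leq1$ and $|\sigma(\widetilde X)|\leq b$. Hence $|4p\,s(x)-4p\,s(x')|\leq2$.
\end{proof}

\begin{lemma}\label{lem:three}
If $3$ divides $p$, then $q\equiv q'\pmod 3$.
\end{lemma}

\begin{proof}
For a compact oriented four-manifold $W$, diagonalize the intersection form on $H_2(W;\Z/3)$. Let $\sigma_3(W)\in\Z/4$ be the number of entries $1$ minus the number of entries $-1$. This is the class of the non-degenerate part in the Witt group of $\Z/3$. Like the signature, it satisfies Novikov additivity and is a bordism invariant of closed four-manifolds. The two invariants agree modulo $4$ on $\mathbb{CP}^2$, and hence on all closed oriented four-manifolds. Therefore
\[
w(\partial W)=\sigma_3(W)-\sigma(W)\in\Z/4
\]
is an invariant of closed oriented three-manifolds. It is additive under disjoint union and changes sign with the orientation.

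If $3$ divides $p$, then $r$ and $r'$ span the same line modulo $3$. So $\sigma_3(X)=\sigma_3(X_0)=0$ by (W3), and $w(\partial X)=w(\partial X_0)$. Since $w(Y)=w(Y')$, we conclude that $w(P)=w(P')$.

To compute $w(P)$ we may assume $0<q<p$. Then $P$ bounds a positive definite linear plumbing, say of rank $k$. Its intersection matrix has determinant $p$ and a principal minor of size $k-1$ equal to $q$. Modulo $3$, the non-degenerate part of this form has rank $k-1$ and determinant $q$. So $w(P)=-1$ if $q\equiv1\pmod 3$, and $w(P)=-3$ if $q\equiv-1\pmod 3$. The same holds for $P'$ and $q'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dedekind}]
By \eqref{eq:mod12},
\[
12p\,\big(s(x)-s(x')\big)\equiv2(q-q')(p-1)(2p-1)\pmod{12}.
\]
The product $(q-q')(p-1)$ is even, because $q$ and $q'$ are odd when $p$ is even. If $3$ does not divide $p$, it divides $(p-1)(2p-1)$. Otherwise it divides $q-q'$, by Lemma~\ref{lem:three}. So $p\,s(x)-p\,s(x')$ is an integer, which is zero by Lemma~\ref{lem:estimate}.
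\end{proof}

\section{Proofs of Theorems~\ref{thm:longitude} and~\ref{thm:Lspace}}\label{sec:floer}

For a closed oriented three-manifold $Y$, let $d_{\mathrm{av}}(Y)$ be the average of $\underline d(Y,\mathfrak t)$ over all torsion spin$^c$ structures $\mathfrak t$. Recall that $g$ is the order of the rational longitude of $M$. For $b_1(M)=1$ and $x,x'\in\Z$, the following is \cite[Theorem~1.6]{Lee}.

\begin{proposition}\label{prop:monotone}
For all rational numbers $x<x'$,
\[
d_{\mathrm{av}}(M_x)-d_{\mathrm{av}}(M_{x'})\ \geq\ s(x)-s(x')+\frac{1-g^{-2}}6\,(x'-x).
\]
\end{proposition}

\begin{proof}
Both sides are additive along chains, so we may assume that $x=q/p$ and $x'=q'/p'$ are neighbours. The slopes $r=pm+ql$ and $r'=p'm+q'l$ then form a basis of $H_1(\partial M)$. Let $W$ be the two-handle cobordism from $M_{x'}$ to $M_x$. It is obtained from $M\times[0,1]$ by gluing on a four-ball. The gluing identifies $\partial M\times[0,1]$ with the exterior of a Hopf link in $\partial B^4$, so that $r$ and $r'$ are the two meridians. By excision and duality,
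\[
H^2(W)\cong H^2(W,B^4)\cong H^2(M,\partial M)\cong H_1(M).
\]
Restriction to the two ends corresponds to the quotient maps to $H_1(M_x)$ and $H_1(M_{x'})$.

Cap off the class $F$ of Section~\ref{subsec:slopes} inside $B^4$ to obtain $\widehat F\in H_2(W)$. Evaluation on $\widehat F$ corresponds to the homomorphism $\varphi$. Since $l=pr'-p'r$, the boundary of $F$ is represented by $g$ parallel copies of a $(p,p')$ torus knot. Hence
\[
\widehat F\cdot\widehat F=-g^2pp'.
\]
The sign depends only on the cyclic order of the slopes $l,r,r'$, so it can be read off from $(-1)$-surgery on the unknot, where $x'=0$ and $x=-1$. Rationally, $H_2(W)$ is spanned by $\widehat F$ and classes from the boundary. So $W$ is negative semidefinite with $b_2^-(W)=1$. The handle is attached along a torsion class, so Theorem~\ref{thm:BG} applies.

A spin$^c$ structure $\s$ on $W$ is torsion on a given end if and only if $c_1(\s)\in A$. Such structures exist, since restriction to an end is surjective, and they form an affine space over $A$. For each of them, Theorem~\ref{thm:BG} reads
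\begin{equation}\label{eq:single}
\underline d(M_x,\s)-\underline d(M_{x'},\s)\geq\frac14-\frac{k(\s)^2}{4g^2pp'},\qquad\text{where }k(\s)=\langle c_1(\s),\widehat F\rangle.
\end{equation}
Fix one such structure $\s_0$. We average \eqref{eq:single} over the family
\[
\s_0+ae+bm+\vartheta,\qquad 0\leq a<gp,\quad 0\leq b<p',\quad\vartheta\in\Theta,
\]
counted with multiplicity. On this family, $k=k(\s_0)+2(a+gb)$.

The integer $a+gb$ is equidistributed modulo $gp$, because $a$ is. It is also equidistributed modulo $gp'$. To see this, write $a=a_0+ga_1$ with $0\leq a_0<g$, and note that for each $a_1$ the numbers $a_0+gb$ run once through $0,\dots,gp'-1$. Now $\Theta$ is the kernel of $\varphi|_A$, while $\varphi(r)=gp$ and $\varphi(r')=gp'$. So our family is equidistributed over $A/\langle r\rangle$ and over $A/\langle r'\rangle$. The left side of \eqref{eq:single} therefore averages to $d_{\mathrm{av}}(M_x)-d_{\mathrm{av}}(M_{x'})$.

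The variance of $k$ on the family is $\frac13\big((g^2p^2-1)+g^2(p'^2-1)\big)$. Its mean is the integer $k(\s_0)+(gp-1)+g(p'-1)$. By adding a multiple of $e$ to $\s_0$, we can make this mean $0$ or $1$. The average of $k^2$ is then at most $\frac13\big(g^2(p^2+p'^2-1)+2\big)$. Hence
\[
d_{\mathrm{av}}(M_x)-d_{\mathrm{av}}(M_{x'})\geq\frac14-\frac{p^2+p'^2+1}{12pp'}+\frac{1-g^{-2}}{6pp'}.
\]
By \eqref{eq:reciprocity}, this is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:longitude}]
A cosmetic pair $x<x'$ satisfies $d_{\mathrm{av}}(M_x)=d_{\mathrm{av}}(M_{x'})$. It also satisfies $s(x)=s(x')$, by Theorem~\ref{thm:dedekind}. Proposition~\ref{prop:monotone} now forces $g=1$.
\end{proof}

As a consequence, the obstruction of Boyer and Lines holds in all rational homology spheres. Earlier results in this direction can be found in \cite{IchiharaJong}.

\begin{corollary}\label{cor:BL}
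Suppose $b_1(M)=1$ and $M$ has a cosmetic pair. Then $M$ is the exterior of a null-homologous knot in a rational homology sphere, and the symmetrized Alexander polynomial satisfies $\Delta_M''(1)=0$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:longitude} gives $g=1$, so the core of the filling $M_0$ is null-homologous. The surgery formula for the Casson--Walker invariant (\cite{Walker}; see also \cite[Proposition~3.1]{NiWu}) then reads, in Walker's normalization,
\[
\lambda(M_x)=\lambda(M_0)-s(x)+x\,\Delta_M''(1).
\]
Apply it to both members of the cosmetic pair and use Theorem~\ref{thm:dedekind}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lspace}]
Suppose $M$ has incompressible boundary, two L-space filling slopes, and a cosmetic pair. Then $b_1(M)=1$, so Corollary~\ref{cor:BL} applies. Write $\Delta_M(t)=\sum_{j\in\Z}a_jt^j$ with $a_j=a_{-j}$. The coefficients of $\Delta_M(t)/(1-t)$ are $b_i=\sum_{j\leq i}a_j$. By Theorem~\ref{thm:RR}, all $b_i$ are non-negative and $\Delta_M$ is not constant. So $b_{-i}>0$ for some $i\geq1$. Since $j^2=\sum_{i=1}^j(2i-1)$, we get
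\[
\Delta_M''(1)=2\sum_{j\geq1}j^2a_{-j}=2\sum_{i\geq1}(2i-1)\,b_{-i}>0.
\]
This contradicts Corollary~\ref{cor:BL}.
\end{proof}

Corollary~\ref{cor:complement} follows, because a non-trivial surgery giving back $Y$ would be a second L-space filling of the exterior of $K$.

\section{Proof of Theorem~\ref{thm:thin}}\label{sec:thin}

In this section, $T$ is a Conway tangle whose two-fold branched cover $M$ has $b_1(M)=1$. The closure of slope $pm+ql$ then has determinant $c|p|$, where $c=g|\Theta|>0$.

\subsection{The skein exact sequence}

Let $i$ and $j$ be the homological and quantum gradings on $\Khr(L)$. Over $\F$, this group does not depend on the basepoint \cite{Shumakovitch}. Let $\sigma(L)$ be the signature, with the convention that it is $-2$ for the positive trefoil. We use the gradings
\[
\kappa=j-2i+\sigma(L)\qquad\text{and}\qquad J=j+3\sigma(L).
\]
A link is thin precisely when $\Khr(L)$ lies in a single $\kappa$-grading.

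Let $D$ be a connected, checkerboard-coloured diagram of $L$ with $n$ crossings, of which $n_+$ are positive. For a crossing $z$, put $\varepsilon(z)=1$ if the $0$-resolution joins the two black corners at $z$, and $\varepsilon(z)=-1$ otherwise. Let $n_*$ be the number of crossings with $\varepsilon=-1$. The Goeritz form is defined on integer functions $u$ on the set of white regions, modulo constants, by
\[
G(u)=\sum_z\varepsilon(z)\big(u(z')-u(z'')\big)^2.
\]
Here $z'$ and $z''$ are the white regions at $z$. We have $|\det G|=\det L$, and the Gordon--Litherland formula \cite{GordonLitherland} reads $\sigma(L)+n_+=\sign G+n_*$.

Consider a generator of the reduced Khovanov complex of $D$, of internal degree $a$, at a vertex of the cube with $b$ one-resolutions. It has $i=b-(n-n_+)$ and $j=a+b+3n_+-2n$. So
\begin{equation}\label{eq:gradings}
\kappa=a-b+\sign G+n_*,\qquad J=a+b-2n+3(\sign G+n_*).
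\end{equation}
In particular, $\kappa$ and $J$ do not depend on the orientation of $L$. The differential lowers $\kappa$ by $2$.

Identify $pm+ql$ with $(p,q)\in\Z^2$. If $v,v'$ is a positively oriented basis of $\Z^2$, then $T(v+v')$ has a diagram with a crossing whose two resolutions are $T(v)$ and $T(v')$. Any two such bases are related by an element of $\mathrm{SL}_2(\Z)$, which is induced by an orientation-preserving homeomorphism of the ball. So which of the two links is the $1$-resolution does not depend on the basis. We may assume that it is $T(v)$, after replacing $l$ by $-l$ if necessary. The results of Sections~\ref{sec:review}--\ref{sec:floer} that we use below are unaffected by this sign.

We index the closures by angles. Let $\Omega\subset\R$ be the set of $\theta$ for which the ray through $(\cos\theta,\sin\theta)$ contains a primitive vector $v_\theta\in\Z^2$. The number $x\in\Q$ corresponds to $\theta=\arctan x$. Define a graded vector space $V(\theta)$ as $\Khr(T(v_\theta))$, with the $\kappa$-grading raised by
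\[
2N\ \text{ if }\ |\theta-N\pi|<\tfrac\pi2,\qquad\qquad 2N+1\ \text{ if }\ \theta=N\pi+\tfrac\pi2,
\]
where $N\in\Z$. Thus
\begin{equation}\label{eq:period}
V_k(\theta+\pi)=V_{k-2}(\theta).
\end{equation}
Call $\alpha<\beta$ in $\Omega$ \emph{adjacent} if $\beta-\alpha<\pi$ and $v_\alpha,v_\beta$ is a basis of $\Z^2$. In that case let $\alpha\oplus\beta\in(\alpha,\beta)$ be the angle of $v_\alpha+v_\beta$.

When none of the three links has determinant zero, the statement about $\kappa$ in the next lemma is due to Manolescu and Ozsv\'ath \cite{MO}.

\begin{lemma}\label{lem:triangle}
For adjacent $\alpha<\beta$ and every $k$, there is an exact sequence
\[
\cdots\to V_k(\beta-\pi)\to V_k(\alpha)\to V_k(\alpha\oplus\beta)\to V_k(\beta)\to V_k(\alpha+\pi)\to\cdots
\]
If $-\frac\pi2<\alpha<\beta<\frac\pi2$, then each of the two maps $V(\alpha)\to V(\alpha\oplus\beta)\to V(\beta)$ raises $J$ by $2$.
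\end{lemma}

\begin{proof}
The angles that occur form a bi-infinite sequence $(\theta_n)$ with $\theta_{n+3}=\theta_n+\pi$ and $\theta_n=\theta_{n-1}\oplus\theta_{n+1}$ for all $n$. Three consecutive terms lie in $(-\frac\pi2,\frac\pi2]$, so we may assume that $\alpha$ and $\beta$ do. Then $v_\alpha=(p,q)$ and $v_\beta=(p',q')$ with $p>0$ and $p'\geq0$.

Choose a diagram $D$ of $T(v_\alpha+v_\beta)$ with a crossing $z$ whose resolutions $D_1$ and $D_0$ represent $T(v_\alpha)$ and $T(v_\beta)$, respectively. After Reidemeister~II moves away from $z$, all three diagrams are connected. Colour them so that $\varepsilon(z)=1$. Then $n_*$ is the same for all three. The Goeritz form $G_1$ of $D_1$ is the restriction of $G$ to the hyperplane $u(z')=u(z'')$, and the Goeritz form of $D_0$ is $G_0=G-(u(z')-u(z''))^2$. As $G_1$ is non-degenerate, there is $t\in\Q$ such that, over $\Q$,
\[
G_0\simeq G_1\oplus\langle t\rangle\qquad\text{and}\qquad G\simeq G_1\oplus\langle t+1\rangle,
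\]
by a change of basis of determinant one. Comparing determinants gives $|t|=p'/p$ and $|t+1|=(p+p')/p$. Hence $t=p'/p\geq0$.

Now consider the short exact sequence of reduced Khovanov complexes
\[
0\to C(D_1)\to C(D)\to C(D_0)\to0.
\]
In the notation of \eqref{eq:gradings}, the inclusion raises each of $b$, $n$ and $\sign G$ by one. So it preserves $\kappa$ and raises $J$ by $2$. The projection preserves $b$ and lowers $n$ by one. If $p'>0$, it preserves $\sign G$, so it also preserves $\kappa$ and raises $J$ by $2$. If $p'=0$, it lowers $\sign G$, and hence $\kappa$, by one; this is compensated by the shift in the definition of $V(\frac\pi2)$. In both cases the connecting map $V(\beta)\to V(\alpha)$ has degree $-2$. By \eqref{eq:period}, the long exact sequence is the one stated.
\end{proof}

\subsection{Extreme diagonals}

Let $\kappa_{\max}(L)$ and $\kappa_{\min}(L)$ be the largest and smallest $\kappa$-gradings in which $\Khr(L)$ is non-zero. The behaviour of the width of $\Khr(T(r))$ as a function of $r$ was studied by Watson \cite{Watson}, and the set of thin slopes by Kotelskiy, Watson, and Zibrowius \cite{KWZ}. We need a statement about the absolute position of the two extremes.

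\begin{proposition}\label{prop:extreme}
Let $x<y<x'$ be rational numbers.
\begin{enumerate}
\item If $\kappa_{\max}(T_x)=\kappa_{\max}(T_{x'})$, then $\kappa_{\max}(T_y)\geq\kappa_{\max}(T_x)$.
\item If $\kappa_{\min}(T_x)=\kappa_{\min}(T_{x'})$, then $\kappa_{\min}(T_y)\leq\kappa_{\min}(T_x)$.
\end{enumerate}
In particular, if $T_x\cong T_{x'}$ and $T_y$ is thin, then $T_x$ is thin.
\end{proposition}

\begin{proof}
Let $\tau(\theta)$ be the top grading of $V(\theta)$. By \eqref{eq:period} and Lemma~\ref{lem:triangle},
\begin{equation}\label{eq:axioms}
\tau(\theta+\pi)=\tau(\theta)+2\qquad\text{and}\qquad\tau(\alpha\oplus\beta)\leq\max\{\tau(\alpha),\tau(\beta)\}.
\end{equation}
Let $\alpha<\beta$ be adjacent. Every element of $\Omega\cap[\alpha,\beta]$ arises from $\alpha$ and $\beta$ by iterating $\oplus$. So $\tau\leq\max\{\tau(\alpha),\tau(\beta)\}$ on $[\alpha,\beta]$. The same bound holds on $[\beta-\pi,\alpha]$, since $\beta-\pi$ and $\alpha$ are adjacent too. By the first part of \eqref{eq:axioms}, it then holds for all $\theta\leq\beta$. So the running maximum $\hat\tau(\beta)=\max_{\theta\leq\beta}\tau(\theta)$ satisfies
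\begin{equation}\label{eq:running}
\hat\tau(\beta)=\max\{\tau(\alpha),\tau(\beta)\}\qquad\text{for \emph{every} }\alpha<\beta\text{ adjacent to }\beta.
\end{equation}
The function $\hat\tau$ is non-decreasing, and $\hat\tau(\theta+\pi)=\hat\tau(\theta)+2$.

Call $\beta$ a \emph{dip} if $\tau(\beta)<\hat\tau(\beta)$. We claim that a dip $\beta$ satisfies
\begin{equation}\label{eq:jump}
\hat\tau(\theta)\geq\hat\tau(\beta)+2\qquad\text{for all }\theta>\beta.
\end{equation}
Indeed, \eqref{eq:running} gives $\tau(\alpha)=\hat\tau(\beta)$ for all $\alpha<\beta$ adjacent to $\beta$. These $\alpha$ accumulate at $\beta-\pi$, as one sees by subtracting large multiples of $v_\beta$ from $v_\alpha$. So one of them has $\alpha+\pi<\theta$, and then $\hat\tau(\theta)\geq\tau(\alpha+\pi)=\hat\tau(\beta)+2$.

Now let $\xi<\beta<\xi'$ be the angles in $(-\frac\pi2,\frac\pi2)$ corresponding to $x<y<x'$. Suppose $\tau(\beta)<\tau(\xi)=\tau(\xi')$. Then $\beta$ is a dip, so $\hat\tau(\xi')\geq\hat\tau(\beta)+2>\tau(\xi')$ by \eqref{eq:jump}. Thus $\xi'$ is a dip as well. Since $\beta+\pi>\xi'$, a second application of \eqref{eq:jump} gives
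\[
\hat\tau(\beta)+2=\hat\tau(\beta+\pi)\geq\hat\tau(\xi')+2\geq\hat\tau(\beta)+4.
\]
This contradiction proves (1).

The argument used only \eqref{eq:axioms}. These properties are shared by the function that sends $\theta$ to minus the bottom grading of $V(-\theta)$, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Let $M$ be the two-fold branched cover of $T$. By Section~\ref{subsec:tangles}, $\partial M$ is incompressible and the thin closure gives an L-space filling of $M$. So $b_1(M)=1$, and the thin closure is $T_y$ for some $y\in\Q$.

Suppose two distinct slopes give isotopic closures. They form a cosmetic pair $x<x'$ for $M$, with $T_x\cong T_{x'}$. We show that $M_x$ and $M_{x'}$ are L-spaces, which contradicts Theorem~\ref{thm:Lspace}.

\medskip\noindent{\bf Case 1: $x<y<x'$.}
By Proposition~\ref{prop:extreme}, the link $T_x\cong T_{x'}$ is thin. So its two-fold branched cover is an L-space.

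\medskip\noindent{\bf Case 2: $y\leq x$ or $y\geq x'$.}
The convex function $f$ of Lemma~\ref{lem:convex} satisfies $f\geq c$, with equality exactly at the L-space slopes. Since $x$ and $x'$ have the same denominator, $f(x)=f(x')$. As $y$ lies outside $(x,x')$, convexity gives $f(x)\leq f(y)=c$. So $M_x$ and $M_{x'}$ are L-spaces.
\end{proof}

\section{Tangles with a split closure}\label{sec:split}

For a link $L$, let $\mu(L)$ be the mean of the grading $J$ over a homogeneous basis of $\Khr(L)$. It is an invariant of unoriented links. We show that, for the tangles in Theorem~\ref{thm:split}, it obeys a formula like the one for the Casson--Walker invariant. This parallels a result of Mullins \cite{Mullins}, who expresses the Casson--Walker invariant of $\Sigma(L)$ in terms of the Jones polynomial and the signature of $L$.

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Since $T$ has no closed components, some closure is a knot, and so $b_1(M)=1$. The split closure has determinant zero, so it is $T(l)$. It has two components, each containing one arc of $T$. We use the notation of Section~\ref{sec:thin} and claim that
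\[
\nu(x)=\mu(T_x)+12\,s(x)
\]
is a non-constant affine function of $x\in\Q$.

First consider integers $n$. The knots $T_n$ are the band sums of $T(l)$ along a fixed band with varying numbers of half twists. The band is non-trivial, since a splitting sphere meeting it in a single arc would give a splitting disk for $T$. By \cite[Theorem~1.8 and Remark~1.9]{Wang}, there are bigraded vector spaces $E$ and $H\neq0$ such that $\Khr(T_n)$ is the direct sum of $E$ and a copy of $H$ whose bigrading is shifted by $\pm(n,2n)$. The sign is independent of $n$. Each $T_n$ is concordant to a connected sum of the two components of $T(l)$ \cite{Miyazaki}, so $\sigma(T_n)$ is constant. Hence $\nu$ is affine and non-constant on $\Z$.

Next, every component of the Khovanov multicurve of $T$ has the slope of the split closure \cite[Theorem~5.6]{KLMWZ}. The gluing theorem and the dimension formula \cite[Theorems~2.3 and~2.5, Lemma~2.10]{KLMWZ} therefore give
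\[
\dim\Khr(T_{q/p})=Np
\]
for a constant $N$. Let $x=q/p<x'=q'/p'$ be neighbours, and put $z=(q+q')/(p+p')$. By counting dimensions, we see that the sequence of Lemma~\ref{lem:triangle} reduces to
\[
0\to\Khr(T_x)\to\Khr(T_z)\to\Khr(T_{x'})\to0.
\]
Both maps raise $J$ by $2$, so
\[
(p+p')\,\mu(T_z)=p\,\mu(T_x)+p'\mu(T_{x'})+2(p-p').
\]
On the other hand, applying \eqref{eq:reciprocity} to $x<z$ and to $z<x'$ gives
\[
(p+p')\,s(z)=p\,s(x)+p's(x')-\tfrac16(p-p').
\]
Hence $(p+p')\,\nu(z)=p\,\nu(x)+p'\nu(x')$. Affine functions satisfy the same recursion, and every rational number arises from two consecutive integers by repeatedly taking mediants. This proves the claim.

Finally, suppose two distinct slopes give isotopic closures. They form a cosmetic pair $x<x'$ with $\mu(T_x)=\mu(T_{x'})$. By Theorem~\ref{thm:dedekind}, also $s(x)=s(x')$. So $\nu(x)=\nu(x')$, a contradiction.
\end{proof}

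\subsection{Towards the Cosmetic Closure Conjecture}

We have not been able to remove the hypothesis on the closure from Theorem~\ref{thm:thin}. Our results do restrict a counterexample $T_x\cong T_{x'}$. The longitude of its two-fold branched cover $M$ is null-homologous, and $s(x)=s(x')$. No closure of $T$ is thin. Moreover, $M$ has at most one L-space slope $y$, and by the argument of Case~2 above, such a slope satisfies $x<y<x'$.

Apart from providing an L-space filling, thinness entered the proof of Theorem~\ref{thm:thin} only in Case~1. So a substitute for Proposition~\ref{prop:extreme} would extend Theorem~\ref{thm:equivariant} to all links whose two-fold branched cover is an L-space. The torus knot $T_{3,5}$, whose cover is the Poincar\'e homology sphere, is a first case that our argument does not reach.

\end{document}
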